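\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[One Force -- One Solution in Every Dimension]{One Force -- One Solution for the Burgers Equation with Poissonian Forcing in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the inviscid Burgers equation on $\R^d$ forced at the points of a homogeneous space-time Poisson process. The amplitudes of the forcing have a power tail, whose order may be arbitrarily high. In every dimension, we prove that each average velocity corresponds to exactly one stationary solution, that this solution attracts all initial conditions with that average velocity, and that all one-sided action minimizers with a given slope coalesce.
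\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}
This paper is devoted to the following theorem. Its precise form is given in Theorems~\ref{thm:confluence}--\ref{thm:1f1s}.

\begin{theorem}\label{thm:informal}
Let $d\ge1$. Consider the inviscid Burgers equation on $\R^d$ with homogeneous Poissonian forcing whose amplitudes have a power tail of any order greater than $2d+2$. For every $v\in\R^d$, there is a unique stationary global solution with average velocity $v$. Almost surely, it attracts all initial conditions with average velocity $v$, and all one-sided minimizers with slope $v$ coalesce.
\end{theorem}

A statement of this kind is called a {\it one force -- one solution principle} (1F1S): the present state of the system is a function of the history of the forcing and of the conserved quantity $v$. Bakhtin and Khanin~\cite{BK18} conjectured that 1F1S holds for randomly forced Hamilton--Jacobi equations on $\R^d$ for every $d$. To our knowledge, for inviscid equations with homogeneous forcing of short range, it has not been proved for any model with $d\ge2$.

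\subsection{Minimizers and shape functions}
The Burgers equation
\[
\partial_tu+(u\cdot\nabla)u=\nabla F,\qquad u=\nabla U,
\]
is solved by minimizing the action $\int(\frac12|\dot\gamma|^2+F(t,\gamma))\,dt$ over paths. Its ergodic theory is therefore the study of long zero temperature directed polymers in the potential $F$. To first order, the minimal action is described by the {\it shape function} $\Lambda(v)$, the action per unit time of a long minimizer with slope $v$.

Bakhtin and Dow~\cite{BD} proved that $\Lambda$ is differentiable for a broad class of $(1+1)$-dimensional polymers in continuous space, using the invariance of the environment under shears. Their motivation was that regularity of $\Lambda$ is the usual first step towards existence and uniqueness of one-sided minimizers. Further regularity results are now available for Poissonian environments~\cite{BE} and for planar lattice models~\cite{OAI1,JRS}.

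In the model studied here, which is the $d$-dimensional weighted version of the model of Bakhtin, Cator and Khanin~\cite{BCK}, $\Lambda$ is quadratic. The difficulty lies in the second step, from the shape function to uniqueness.

\subsection{One force -- one solution}
On the torus, 1F1S was proved in~\cite{EKMS} for $d=1$ and in~\cite{IK} for all $d$. Forcing on $\R^d$ that confines the minimizers to a bounded region was treated in~\cite{HK}. For homogeneous forcing on the line, 1F1S was proved in~\cite{BCK,Bak16} for the inviscid equation; see~\cite{BL,DGR,Li} for the viscous one. For $d\ge3$, positive viscosity and weak forcing, there is a perturbative theory, see~\cite{Kifer}. It has no inviscid counterpart.

The proofs on the line rely on the order of $\R$. Paths in the plane are forced to cross, and this underlies the uniqueness and coalescence arguments going back to Licea and Newman~\cite{LN}. In higher dimensions, curvature of the shape still yields the existence of one-sided geodesics, as in~\cite{Newman,HN}, but two geodesics have no topological reason to meet. The closest work in general dimension that we know of is that of Alexander~\cite{Alex23}. Under unproven hypotheses on curvature and fluctuations, he shows that geodesic rays in first passage percolation gather into sparse bundles.

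\subsection{The assumptions, the argument, and other models}
The power tail is used only to show that the error in the shape theorem is at least a positive power of time along some sequence of times, that is, that the fluctuation exponent $\chi$ is positive. Our theorems hold for every law of amplitudes with a finite moment of order greater than $2d+2$ and with $\chi>0$. We do not prove that $\chi>0$ for bounded amplitudes, so for those the result remains conditional. We also do not treat positive viscosity, smooth forcing, or non-quadratic kinetic energy.

The argument that replaces planarity is as follows. Suppose that some time window contains an unusually good path. Every long minimizer passing nearby has the option of using it, so every such minimizer must do almost as well in this window. By the van den Berg--Kesten (BK) inequality, two disjoint unusually good paths are much less likely than one. Hence the minimizers meet.

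For this to prove an almost sure statement, the event just described must have probability bounded away from zero on infinitely many scales. No logarithmic losses are affordable, although the size of the fluctuations is unknown. We work on scales where the mean error is dominated by power functions on both sides. On these scales all our estimates hold with uniform constants.

Several ingredients are borrowed. The special scales are the P\'olya peaks of function theory, and record scales play a similar role in the work of Basu, Sidoravicius and Sly~\cite{BSS} on planar first passage percolation. The use of the BK inequality to force coalescence under upper tail conditioning appears, for exactly solvable planar models, in the work of Ganguly, Hegde and Zhang~\cite{GHZ}. Our straightness estimate follows Newman~\cite{Newman}, and the rate in the shape theorem follows the approximate subadditivity idea of Alexander~\cite{Alex97}.

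\section{The setting and statements of main results}\label{sec:setting}

\subsection{The model and its shape function}
The environment $\omega$ is a Poisson process of unit intensity on $\R\times\R^d$, defined on a complete probability space. Its points, called {\it forcing points}, carry independent amplitudes distributed as a random variable $\xi>0$. We always assume that
\begin{equation}\label{eq:moment}
\E\,\xi^q<\infty\quad\text{for some }q>2d+2.
\end{equation}
The power tail condition of Theorem~\ref{thm:informal} is that, for some $\alpha<\infty$,
\begin{equation}\label{eq:tail}
\Prb\{\xi>s\}\ge s^{-\alpha}\quad\text{for an unbounded set of }s>0.
\end{equation}
Both conditions hold for every regularly varying tail of order greater than $2d+2$.

For an absolutely continuous path $\gamma:[s,t]\to\R^d$, let $K(\gamma)=\frac12\int_s^t|\dot\gamma|^2$. Let $\xi(\gamma)$ be the sum of the amplitudes of the forcing points on the graph of $\gamma$ with times in $[s,t)$. The action of $\gamma$ is
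\[
A(\gamma)=K(\gamma)-\xi(\gamma).
\]
For $P=(s,y)$ and $Q=(t,x)$ with $s<t$, let $A(P,Q)=A(s,y;t,x)$ be the infimum of the action over paths from $P$ to $Q$. Paths attaining it are called {\it minimizers}. As in~\cite{BCK}, the Burgers dynamics is defined on velocity potentials by the Lax--Oleinik formula
\[
\Phi^{s,t}W(x)=\inf_{y\in\R^d}\big(W(y)+A(s,y;t,x)\big).
\]

Set $f=-\inf_{t>0}t^{-1}\E A(0,0;t,0)$ and $k(P,Q)=|x-y|^2/(2(t-s))$. The {\it surplus} $w(P,Q)$ is defined by
\[
A(P,Q)=k(P,Q)-f\,(t-s)-w(P,Q).
\]
We write $w_t=w(0,0;t,0)$ and define
\[
h(t)=\E\,(w_t)_-,\qquad \chi=\limsup_{t\to\infty}\frac{\log h(t)}{\log t}.
\]
Since $\E w_t\le0$, we also have $\E(w_t)_+\le h(t)$. Thus $h(t)$ is within a factor of two of $\E|w_t|$. The next theorem says that the shape function is $\Lambda(v)=\frac12|v|^2-f$, and it bounds the error from both sides.

\begin{theorem}\label{thm:shape}
Under \eqref{eq:moment}, we have $0\le f<\infty$ and $\chi\le1-\frac1{2d+2}$. If \eqref{eq:tail} also holds, then $\chi\ge1/\alpha$.
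\end{theorem}

\subsection{The main results}
In the following three theorems we assume \eqref{eq:moment} and $\chi>0$. In particular, they hold under \eqref{eq:moment} and \eqref{eq:tail}. The dimension $d\ge1$ and the slope $v\in\R^d$ are arbitrary and fixed. Define the cones
\[
\cC(v,\delta,N)=\{(s,y):\ s\le-N,\ |y-vs|\le\delta|s|\}.
\]

\begin{theorem}\label{thm:confluence}
Almost surely, for every compact $\cK\subset\R\times\R^d$, there are $\delta,N>0$ with the following property. Any two minimizers that start in $\cC(v,\delta,N)$ and end in $\cK$ have a common forcing point that is earlier than all points of $\cK$.
\end{theorem}

A path $\gamma:(-\infty,t]\to\R^d$ is a {\it one-sided minimizer with slope $v$} if its restrictions to compact intervals are minimizers and $\gamma(s)/s\to v$ as $s\to-\infty$.

\begin{theorem}\label{thm:minimizers}
Almost surely, every point of $\R\times\R^d$ is the endpoint of a one-sided minimizer with slope $v$, and any two one-sided minimizers with slope $v$ coincide at all sufficiently negative times. For a fixed endpoint, this minimizer is almost surely unique.
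\end{theorem}

Let $\HH(v)$ be the set of continuous $W:\R^d\to\R$ with $W(y)-v\cdot y=o(|y|)$ as $|y|\to\infty$. These are the potentials with average velocity $v$. A function $U$ on $\R\times\R^d$ is a {\it global solution} if $U(t,\cdot)=\Phi^{s,t}U(s,\cdot)$ for all $s<t$. A random global solution, possibly defined on an extension of the probability space, is {\it stationary with average velocity $v$} if the law of $U(t,\cdot)-U(t,0)$ does not depend on $t$ and is concentrated on $\HH(v)$.

\begin{theorem}\label{thm:1f1s}
There is a stationary global solution $U_v$ with average velocity $v$ and $U_v(0,0)=0$ that has the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item The increments of $U_v$ are equivariant under space-time shifts of $\omega$. Its increments at times up to $t$ are determined by the forcing before time $t$.
\item Almost surely, for every $W\in\HH(v)$, every compact $\cK$, and all sufficiently negative~$s$,
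\[
\Phi^{s,t}W(x)-\Phi^{s,0}W(0)=U_v(t,x),\qquad (t,x)\in\cK.
\]
\item Every stationary global solution with average velocity $v$ almost surely equals $U_v$ up to an additive constant. The law of $U_v(0,\cdot)$ is the only invariant distribution on $\HH(v)$ of the Markov process $\Phi^{0,t}W-\Phi^{0,t}W(0)$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (b) is an equality. On a compact set, the initial condition is completely forgotten after a finite time.
\end{remark}

The rest of the paper is arranged as follows. In Section~\ref{sec:env}, we choose the scales and state the estimates that hold on them. Theorems~\ref{thm:confluence}--\ref{thm:1f1s} are proved in Section~\ref{sec:proofs}. The more standard arguments come last: Section~\ref{sec:shape} contains the proof of Theorem~\ref{thm:shape}, and Section~\ref{sec:aux} contains the proofs of three auxiliary lemmas.

\section{The Sheared and Rescaled Environment}\label{sec:env}

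\subsection{Shears}
A shear $(t,x)\mapsto(t,x+y_0+vt)$ preserves the law of $\omega$. It changes the action of every path from $P$ to $Q$ by the same amount as it changes $k(P,Q)$. Hence it maps minimizers to minimizers and leaves the surplus unchanged. In particular,
\[
w(s,y;t,x)\stackrel d=w_{t-s}.
\]
Concatenation of paths gives, for points $P_0,\dots,P_m$ with increasing times,
\begin{equation}\label{eq:chain}
w(P_0,P_m)\ge\sum_{i=1}^m\big(w(P_{i-1},P_i)-k(P_{i-1},P_i)\big)+k(P_0,P_m).
\end{equation}
Equality holds if the points lie on one minimizer. The straight path gives
\begin{equation}\label{eq:trivial}
w(s,y;t,x)\ge-f\,(t-s),\qquad\text{so}\quad h(t)\le ft.
\end{equation}

\begin{lemma}\label{lem:exist}
Almost surely, any two points with distinct times are joined by a finite nonzero number of minimizers, the functions $A(P;t,\cdot)$ are continuous, and the minimizer between any two forcing points is unique. For fixed $Q$, the minimizer from any earlier forcing point to $Q$ is almost surely unique.
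\end{lemma}

The proof is in Section~\ref{sec:aux}.

\subsection{Choosing the scales}
By Theorem~\ref{thm:shape} and the assumption $\chi>0$, we can fix $a$ and $b$ with
\[
0<b<\chi<a<1,\qquad\text{and set}\quad g(t)=\max(t^a,t^b).
\]
Given $T$ with $h(T)>0$, divide times by $T$, positions by $\sqrt{Th(T)}$, and amplitudes by $h(T)$. This divides all actions by $h(T)$. The result is again a homogeneous marked Poisson environment, and we keep the notation $A,f,w,h$ for it. It satisfies $h(1)=1$. We call it {\it normalized} if
\[
h(t)\le2g(t),\qquad t>0.
\]

\begin{lemma}\label{lem:peaks}
There are $T_n\to\infty$ with $h(T_n)\to\infty$ for which the rescaled environments are normalized.
\end{lemma}

\begin{proof}
For $R>0$, the supremum of $h(t)/g(t/R)$ over $t>0$ is finite, by \eqref{eq:trivial} and $\chi<a$. Choose $T=T(R)$ at which the ratio is at least half of the supremum. Since $g(st)\le g(s)g(t)$,
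\[
h(t)\le2h(T)\frac{g(t/R)}{g(T/R)}\le2h(T)g(t/T).
\]
So the environment rescaled by $T$ is normalized. Moreover,
\[
\frac{h(T)}{T^b}\ge\frac{h(T)}{R^bg(T/R)}\ge\frac12\sup_{t\le R}\frac{h(t)}{t^b},
\]
which tends to infinity with $R$ because $\chi>b$. As $h(T)\le fT$, both $T$ and $h(T)$ tend to infinity.
\end{proof}

In statements about normalized environments, all constants depend only on $d,a,b$ and on the parameters indicated. In particular, they do not depend on the intensity, on the law of the amplitudes, or on $f$.

\subsection{Estimates in a normalized environment}
The next two lemmas are proved in Section~\ref{sec:aux}. Set $p=\max(4d,2(d+1)/b)$ and $\kappa=(1-a)/(2d+2)$.

\begin{lemma}\label{lem:moments}
In a normalized environment, $\|(w_t)_-\|_p\le Cg(t)$ for all $t>0$.
\end{lemma}

For $t,V>0$, $\varepsilon\in(0,1)$ and an integer $j\ge0$, write $t_j=2^jt$. Let $E_j(t,V,\varepsilon)$ be the event that
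\begin{equation}\label{eq:E}
|w(s,y;s',x)|\le\varepsilon2^{-\kappa j}\Big(V^2t_j+\frac{|x|^2+|y|^2}{t_j}\Big)
\end{equation}
for all $x,y\in\R^d$ and all $s,s'\in[-t_j,0]$ with $s'-s\ge t_j/8$. Let $E(t,V,\varepsilon)=\bigcap_{j\ge0}E_j(t,V,\varepsilon)$.

\begin{lemma}\label{lem:uniform}
In a normalized environment,
\[
\Prb\big(E(t,V,\varepsilon)^c\big)\le C\varepsilon^{-d-1}\frac{g(t)}{V^2t}.
\]
\end{lemma}

On this event, minimizers coming from a cone stay in a slightly wider cone.

\begin{lemma}\label{lem:straight}
There is $\varepsilon_0\in(0,1/20)$ such that the following holds on $E(t,V,\varepsilon_0)$. Let $P=(-n,y')$ with $n\ge2t$ and $|y'|\le Vn$, and let $y\in\R^d$. Then every minimizer $\gamma$ from $P$ to $(0,y)$ satisfies
\begin{equation}\label{eq:straight}
|\gamma(-s)-y|\le4s\,(V+|y|/t),\qquad t\le s\le n/2.
\end{equation}
Moreover,
\begin{equation}\label{eq:envelope}
|A(P;0,y)-A(P;0,0)|\le60\big(V^2t+|y|^2/t\big).
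\end{equation}
\end{lemma}

\begin{proof}
Put $\beta(s)=(\gamma(-s)-y)/s$ and $\Theta(s)=V+|y|/t+|\beta(s)|$. Suppose that $s\ge t$ and $2s\le s'\le\min(4s,n)$. Choose $j$ with $t_j/2<s'\le t_j$. Equality in \eqref{eq:chain}, for the points of $\gamma$ at times $-s',-s,0$, expresses
\[
\frac{ss'}{2(s'-s)}|\beta(s)-\beta(s')|^2
\]
as a signed sum of three surpluses. By \eqref{eq:E}, each has absolute value at most $3\varepsilon_02^{-\kappa j}t_j\max(\Theta(s),\Theta(s'))^2$. Since $t_j\le8s$, we get
\[
|\beta(s)-\beta(s')|\le\eta_j\max(\Theta(s),\Theta(s')),\qquad \eta_j=12\sqrt{\varepsilon_0}\,2^{-\kappa j/2}.
\]
Choose $\varepsilon_0$ so that $\sum_{j\ge0}\eta_j\le1/2$. Then $\Theta(s)\le\Theta(s')/(1-\eta_j)$. Any $s\in[t,n/2]$ can be joined to $n$ by steps with ratios in $[2,4]$, and these steps have distinct indices $j$. Thus $\Theta(s)\le2\Theta(n)\le4(V+|y|/t)$, which gives \eqref{eq:straight}.

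For \eqref{eq:envelope}, take a minimizer from $P$ to one of the points $(0,y)$, $(0,0)$. Its position $y_1$ at time $-t$ satisfies $|y_1|\le4Vt+5|y|$, and the same bound holds for the distance from $y_1$ to the other of $y$, $0$. Redirect the path to that other point after time $-t$. By \eqref{eq:E} with $j=0$, this increases the action by at most
\[
\frac{(4Vt+5|y|)^2}{2t}+2\varepsilon_0\Big(V^2t+\frac{|y_1|^2+|y|^2}{t}\Big)\le60\Big(V^2t+\frac{|y|^2}t\Big).\qedhere
\]
\end{proof}

Finally, we compare free endpoints with fixed ones. Let
\[
X(t,r)=\sup_{|x|,|y|\le r}w(0,y;t,x).
\]

\begin{lemma}\label{lem:connect}
Let $0<\tau\le t$, $r,z>0$ and $u\in\R$. Then
\[
\Prb\big\{X(t,r)>u,\ w(-\tau,0;t+\tau,0)\le u-3r^2/\tau-z\big\}\le\frac{2h(\tau)}z\,\Prb\{X(t,r)>u\}.
\]
In particular, if $z\ge4h(\tau)$, then $\Prb\{X(t,r)>u\}\le2\,\Prb\{w_{t+2\tau}>u-3r^2/\tau-z\}$.
\end{lemma}

\begin{proof}
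Almost surely there is no forcing point at time $0$. Then $w(0,y;t,x)$ is a supremum of continuous functions of $(y,x)$, one for each finite sequence of forcing points. So on $\{X(t,r)>u\}$ we can select the first pair $(y,x)$, from a fixed countable dense set, with $|x|,|y|\le r$ and $w(0,y;t,x)>u$. This choice depends only on the forcing in $[0,t)$. Given that forcing, $w(-\tau,0;0,y)$ and $w(t,x;t+\tau,0)$ are distributed as $w_\tau$. Their sum is below $-z$ with conditional probability at most $2h(\tau)/z$. The kinetic terms in \eqref{eq:chain} for the three links add up to at most $3r^2/\tau$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:confluence}, \ref{thm:minimizers} and \ref{thm:1f1s}}\label{sec:proofs}

We first show that a positive surplus occurs with probability bounded below. We then construct a window in which all competitive paths meet, and deduce the main theorems.

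\subsection{Positive surplus}
The identity $h(1)=1$ does not by itself prevent $w_1$ from being concentrated near $-1$. The next lemma uses the bound on $h$ at other times to exclude this.

\begin{lemma}\label{lem:positive}
There is $c_0>0$ such that in every normalized environment
\[
\Prb\{w_{t_*}\ge c_0\}\ge c_0\quad\text{for some }t_*\in[1/2,2].
\]
\end{lemma}

\begin{proof}
Suppose not. Then there is a sequence of normalized environments along which $(w_t)_+\to0$ in probability for every $t\in[1/2,2]$. We will show that the surplus over a long time is then too negative.

Since $h(1)=1$, Lemma~\ref{lem:moments} and the Paley--Zygmund inequality give $\Prb\{w_1\le-1/2\}\ge c_1>0$. Fix $\eta\in(0,1/4)$ with $32\eta^b\le c_1/2$, and set $\ell=1-2\eta$ and $r^2=\eta/24$. Lemma~\ref{lem:connect}, with $t=\ell$, $\tau=\eta$, $u=-1/4$ and $z=1/8$, yields
\begin{equation}\label{eq:badblock}
\Prb\{X(\ell,r)\le-1/4\}\ge c_1/2.
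\end{equation}
Also, for all fixed $R,u>0$,
\begin{equation}\label{eq:nogood}
\Prb\{X(\ell,R)>u\}\to0
\end{equation}
along our sequence. Indeed, choose $\tau\le1/2$ with $8\tau^b\le u/4$, and choose $r'$ with $3r'^2/\tau=u/4$. By Lemma~\ref{lem:connect}, $\Prb\{X(\ell,r')>u\}\le2\Prb\{w_{\ell+2\tau}>u/2\}\to0$. The variable $X(\ell,R)$ is at most the maximum of a fixed number of sheared copies of $X(\ell,r')$.

Let $m$ be a large integer. Let $\gamma$ be a minimizer from $(0,0)$ to $(m\ell,0)$, and put $x_i=\gamma(i\ell)$. We call the intervals $[i\ell,(i+1)\ell)$, $0\le i<m$, blocks. We have
\begin{equation}\label{eq:blocks}
w_{m\ell}=\sum_{i=0}^{m-1}\Big(w\big(i\ell,x_i;(i+1)\ell,x_{i+1}\big)-\frac{|x_{i+1}-x_i|^2}{2\ell}\Big).
\end{equation}
With probability at least $3/4$,
\begin{equation}\label{eq:markov}
w_{m\ell}\ge-8m^a.
\end{equation}
Apply Lemma~\ref{lem:uniform} with $V=m$ and $\varepsilon=1/4$ to the intervals $[0,i\ell]$ and $[i\ell,m\ell]$, $0<i<m$. Outside an event of probability $C/m$, we obtain $w_{m\ell}\le m^3/4-|x_i|^2/(4m)$ for all these $i$. Together with \eqref{eq:markov}, this gives $|x_i|\le2m^2$.

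Take an $r/2$-net of at most $Cm^{2d}$ points in the ball of radius $2m^2$. Call a block {\it bad} for a net point $z$ if all surpluses across this block with both endpoints within distance $r$ of $z$ are at most $-1/4$. Let $L=\lceil\log^2m\rceil$. By \eqref{eq:badblock} and the independence of blocks, outside an event of probability $Cm^{2d+1}(1-c_1/2)^L$, every run of $L$ consecutive blocks contains a bad block for each net point.

Fix $m$ so large that the last two exceptional probabilities add up to at most $1/4$, and so that
\begin{equation}\label{eq:mlarge}
1-\lfloor m/L\rfloor\min\Big(\frac14,\frac{r^2}{8L}\Big)<-8m^a.
\end{equation}
By \eqref{eq:nogood}, far enough along our sequence the following has probability at least $3/4$: all surpluses across the $m$ blocks with endpoints in the ball are at most $1/m$. So all the events described above occur together with positive probability.

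On their intersection, consider $\lfloor m/L\rfloor$ disjoint runs of $L$ blocks. If the points $x_i$ of a run move farther than $r/2$ from the first of them, the kinetic terms of this run add up to at least $r^2/(8L)$. Otherwise they stay within distance $r$ of one net point, and one surplus of the run is at most $-1/4$. The positive surpluses in \eqref{eq:blocks} add up to at most $1$. Hence $w_{m\ell}$ is at most the left side of \eqref{eq:mlarge}, contradicting \eqref{eq:markov}.
\end{proof}

\subsection{A window in which all competitive paths meet}
We use the BK inequality for marked Poisson processes~\cite{vdB} in the following form. Let $B$ be the event that $\omega$ contains a finite set of marked points belonging to a given measurable family. Then the probability that $\omega$ contains two disjoint such sets is at most $\Prb(B)^2$. (The case of an unbounded region follows from that of a bounded one by monotone convergence.)

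\begin{proposition}\label{prop:window}
For every $M>0$, there is $c(M)>0$ with the following property. In every normalized environment, there are $t\ge1$ and an event $G$, determined by the forcing in $[0,t)$, with $\Prb(G)\ge c(M)$. On $G$, any two paths $\gamma:[0,t]\to\R^d$ satisfying
\begin{equation}\label{eq:competitive}
A(\gamma)-\frac{|\gamma(0)|^2}{100t}+\frac{|\gamma(t)|^2}{4t}\le A(0,0;t,0)+Mt^a
\end{equation}
have a common forcing point.
\end{proposition}

\begin{proof}
{\it Step 1: the tail of the surplus.} Let $a'=(1+a)/2$. For $s>0$, define
\[
\pi(s)=\sup_{t\ge1}\Prb\{w_t>st^{a'}\},\qquad \bar\pi(s)=\sup_{s'\ge s}(s'/s)^{1/2}\pi(s').
\]
Markov's inequality gives $\pi(s)\le\bar\pi(s)\le2/s$. The function $\sqrt s\,\bar\pi(s)$ is nonincreasing, and $\sum_{j\ge0}\pi(2^js)\le4\bar\pi(s)$.

By Lemma~\ref{lem:positive}, \eqref{eq:chain} and independence, $\Prb\{w_{mt_*}\ge c_0m\}\ge c_0^m$ for $m\in\N$. Taking $m=\lceil Cs^{1/(1-a')}\rceil$, we obtain
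\begin{equation}\label{eq:pilower}
\bar\pi(s)\ge\exp\big(-Cs^{1/(1-a')}\big),\qquad s\ge1.
\end{equation}
Fix $\eta\in(0,1/10)$ so small that $\theta=1-5\eta$ satisfies
\begin{equation}\label{eq:theta}
\theta^{-1/(1-a')}<2.
\end{equation}

\smallskip
{\it Step 2: free endpoints.} For a path $\gamma$ from $(0,y)$ to $(t,x)$, set
\[
S(\gamma)=-A(\gamma)-ft+\frac{|y|^2}{100t}-\frac{|x|^2}{4t}.
\]
Condition \eqref{eq:competitive} says that $S(\gamma)\ge w_t-Mt^a$. Since $\frac12|x-y|^2+\frac18|x|^2\ge\frac1{10}|y|^2$,
\begin{equation}\label{eq:Sbound}
S(\gamma)\le w(0,y;t,x)-\frac{|x|^2+|y|^2}{12t}.
\end{equation}
Let $B(t,s)$ be the event that some path satisfies $S(\gamma)>(1-\eta)st^{a'}$. We claim that
\begin{equation}\label{eq:free}
\Prb(B(t,s))\le C_1\bar\pi(\theta s),\qquad t\ge1,\quad s\ge16/\eta.
\end{equation}
Write $u=(1-\eta)st^{a'}$. By \eqref{eq:Sbound}, on $B(t,s)$ there is $j\ge0$ such that
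\[
X\big(t,(24\cdot2^jut)^{1/2}\big)>2^ju.
\]
The left side is at most the maximum of $C$ sheared copies of $X(t,r)$, where $3r^2=\eta^22^jut$. Apply Lemma~\ref{lem:connect} with $\tau=\eta t$ and $z=\eta2^ju\ge8t^a\ge4h(\tau)$. It gives
\[
\Prb\{X(t,r)>2^ju\}\le2\,\Prb\big\{w_{(1+2\eta)t}>(1-2\eta)2^ju\big\}\le2\pi(2^j\theta s),
\]
because $(1-\eta)(1-2\eta)/(1+2\eta)\ge\theta$. Summing over $j$ proves \eqref{eq:free}.

\smallskip
{\it Step 3: the choice of level.} Let $C_2=4C_1^2$, $s_0=\max(16/\eta,M/\eta,4C_2)$ and $s_i=\theta^{-i}s_0$. Then $C_2\bar\pi(s_0)\le1/2$. If $\bar\pi(s_{i+1})\le C_2\bar\pi(s_i)^2$ for all $i<m$, then $C_2\bar\pi(s_m)\le2^{-2^m}$. By \eqref{eq:pilower} and \eqref{eq:theta}, this is impossible for some $m=m(M)$. Hence there is $i<m(M)$ with
\begin{equation}\label{eq:level}
\bar\pi(s_{i+1})>C_2\bar\pi(s_i)^2.
\end{equation}
By the definition of $\bar\pi$, there are $s\ge s_{i+1}$ and $t\ge1$ such that
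\begin{equation}\label{eq:rho}
\rho:=\Prb\{w_t>st^{a'}\}\ge\tfrac12(s_{i+1}/s)^{1/2}\,\bar\pi(s_{i+1}).
\end{equation}
Here $\bar\pi(s_{i+1})$ is bounded below in terms of $M$, by \eqref{eq:pilower}. Since $\rho\le2/s$, inequality \eqref{eq:rho} bounds $s$ from above, and therefore $\rho$ from below, in terms of $M$. Moreover, $\bar\pi(\theta s)^2\le(s_{i+1}/s)\bar\pi(s_i)^2$. So \eqref{eq:rho}, \eqref{eq:level} and \eqref{eq:free} imply
\[
\rho\ge\tfrac12C_2\bar\pi(\theta s)^2\ge2\,\Prb(B(t,s))^2.
\]

\smallskip
{\it Step 4: the BK inequality.} Let $D$ be the event that there are two paths with $S(\gamma)>(1-\eta)st^{a'}$ and no common forcing point in $[0,t)$. The forcing points of either path are enough to guarantee $B(t,s)$. Hence $\Prb(D)\le\Prb(B(t,s))^2\le\rho/2$. Let
\[
G=\{w_t>st^{a'}\}\setminus D.
\]
Then $\Prb(G)\ge\rho/2$. On $G$, a path satisfying \eqref{eq:competitive} has $S(\gamma)>st^{a'}-Mt^a\ge(1-\eta)st^{a'}$. Thus any two such paths have a common forcing point.
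\end{proof}

\subsection{Confluence of minimizers}
\begin{proof}[Proof of Theorem~\ref{thm:confluence}]
By shear invariance, we may take $v=0$. Consider a normalized environment and, for now, an arbitrary $t\ge1$. Our window will be $[-2t,-t)$. We define one event before it and one after it.

Let $\tau=6000t$ and $V^2=M_1\tau^{a-1}$. Let $G_-$ be the event $E(\tau,V,\varepsilon_0)$, shifted so that its time intervals end at $-2t$. Let $G_+$ be the event $E_0(2t,V',\varepsilon_0)$ with $V'^2=M_1(2t)^{a-1}$, shifted so that its time interval is $[-t,t]$. By Lemma~\ref{lem:uniform}, we can fix $M_1$, independent of $t$, so that both events have probability at least $1/2$.

On $G_-$, \eqref{eq:envelope} shows that for all $P\in\cC(0,V/2,2t+2\tau)$ and all $y$,
\begin{equation}\label{eq:past}
A(P;-2t,y)-A(P;-2t,0)\ge-\frac{|y|^2}{100t}-\frac M2t^a.
\end{equation}
Let $\cK_0=\{(\sigma,\zeta):|\sigma|\le1/2,\ |\zeta|\le1\}$. On $G_+$, for all $Q=(\sigma,\zeta)\in\cK_0$ and all $x$,
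\begin{equation}\label{eq:future}
\begin{aligned}
A(-t,x;Q)-A(-t,0;Q)&\ge\frac{|x|^2-2|x|}{2(t+\sigma)}-2\varepsilon_0\Big(2V'^2t+\frac{|x|^2+1}{2t}\Big)\\
&\ge\frac{|x|^2}{4t}-\frac M2t^a.
\end{aligned}
\end{equation}
The constant $M$ in these two bounds does not depend on $t$.

Now choose $t$ and $G$ by Proposition~\ref{prop:window} for this $M$, and shift $G$ to the window. The events $G_-$, $G$ and $G_+$ depend on disjoint time intervals. So their intersection has probability at least $c(M)/4$.

On this intersection, consider a minimizer from $P\in\cC(0,V/2,2t+2\tau)$ to $Q\in\cK_0$. Let $\gamma$ be its part from $(-2t,y)$ to $(-t,x)$. Minimality gives
\begin{multline*}
A(P;-2t,y)+A(\gamma)+A(-t,x;Q)\\
\le A(P;-2t,0)+A(-2t,0;-t,0)+A(-t,0;Q).
\end{multline*}
By \eqref{eq:past} and \eqref{eq:future}, $\gamma$ satisfies the shifted version of \eqref{eq:competitive}. Hence any two such minimizers have a common forcing point in the window, which precedes $\cK_0$.

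Apply this to the scales $T_n$ of Lemma~\ref{lem:peaks}. In the original coordinates, $\cK_0$ becomes $\{|\sigma|\le T_n/2,\ |\zeta|\le\sqrt{T_nh(T_n)}\}$, and every compact set lies in these sets for all large $n$. With probability at least $c(M)/4$, the event constructed above occurs for infinitely many $n$. So the conclusion of the theorem has positive probability.

That conclusion defines a measurable event, since it is built by countable operations from projections of Borel sets and the probability space is complete. The event is invariant under time shifts, since a shifted cone contains a cone $\cC(0,\delta',N')$. Time shifts of $\omega$ are ergodic, so its probability is one.
\end{proof}

\subsection{One-sided minimizers and global solutions}
After a shear and one rescaling, we may assume that $v=0$ and that the environment is normalized. Lemma~\ref{lem:uniform} and the Borel--Cantelli lemma show that, almost surely,
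\begin{equation}\label{eq:BC}
\parbox{0.82\textwidth}{for all $m\in\Z$ and all rational $V>0$, $\varepsilon\in(0,1)$, the event $E(2^i,V,\varepsilon)$, shifted to end at time $m$, holds for all large $i$.}
\end{equation}
We work on the event where \eqref{eq:BC} and the conclusions of Lemma~\ref{lem:exist} and Theorem~\ref{thm:confluence} hold.

\begin{proof}[Proof of Theorem~\ref{thm:minimizers}]
Let $Q=(t,x)$, and let $\gamma_n$ be a minimizer from $(-n,0)$ to $Q$. For an integer $m<t$, apply Theorem~\ref{thm:confluence} to $\cK=\{Q,(m,0)\}$, and fix $n_0\ge N$. Every $\gamma_n$ with $n\ge N$ passes, before time $m$, through one of the finitely many forcing points of $\gamma_{n_0}$. So the restrictions of these paths to $[m,t]$ form a finite set. A diagonal subsequence is eventually constant on every compact interval, and its limit $\gamma$ is a one-sided minimizer ending at $Q$.

By \eqref{eq:BC} and \eqref{eq:straight}, for every rational $V>0$ and all large $i$,
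\[
|\gamma(m-s)-\gamma(m)|\le4s\big(V+2^{-i}|\gamma(m)|\big),\qquad s\ge2^i.
\]
Thus $\gamma$ has slope $0$.

Two one-sided minimizers with slope $0$ eventually lie in any cone $\cC(0,\delta,N)$. Applying Theorem~\ref{thm:confluence} to larger and larger sets $\cK$, we see that they have common forcing points at arbitrarily negative times. By Lemma~\ref{lem:exist}, they agree between any two of these points, so they coalesce. If both end at a fixed $Q$, the last assertion of that lemma shows that they almost surely agree everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1f1s}]
Let $\cK$ be a compact set containing the origin $O$. Take $\delta$ and $N$ from Theorem~\ref{thm:confluence}, with $-N$ earlier than $\cK$. Let $P,P'\in\cC(0,\delta,N)$ and $Q,Q'\in\cK$. Minimizers from $P$ to $Q'$ and from $P'$ to $Q$ meet. Exchanging their final parts gives
\[
A(P,Q)+A(P',Q')\le A(P,Q')+A(P',Q).
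\]
By symmetry, equality holds. Therefore
\begin{equation}\label{eq:U}
U_0(Q)=A(P,Q)-A(P,O),\qquad Q\in\cK,
\end{equation}
does not depend on $P\in\cC(0,\delta,N)$. Any two of our cones intersect, so \eqref{eq:U} defines $U_0$ consistently on $\R\times\R^d$. The same is true of shifted cones, and (a) follows.

The triangle inequality for $A$ gives $U_0(t,x)\le U_0(s,y)+A(s,y;t,x)$. Equality holds at $y=\gamma(s)$, where $\gamma$ is the limit of minimizers to $(t,x)$ constructed in the previous proof. So $U_0$ is a global solution. The function $U_0(0,\cdot)$ is continuous by \eqref{eq:U}. By \eqref{eq:BC} and \eqref{eq:envelope} with $t=2^i\in[|y|/V,2|y|/V]$, we have $|U_0(0,y)|\le180V|y|$ for large $|y|$. Hence $U_0(0,\cdot)\in\HH(0)$, and $U_0$ is stationary by (a).

To prove (b) and (c), consider any times $s_n\to-\infty$ and functions $W_n$ with
\begin{equation}\label{eq:data}
\sup_y\frac{|W_n(y)-v\cdot y|}{|s_n|+|y|}\to0.
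\end{equation}
The shear that reduces $v$ to $0$ preserves this condition, so we continue to take $v=0$. By \eqref{eq:BC}, $w(s,y;Q)=o(|s|+|y|^2/|s|)$ as $s\to-\infty$, uniformly in $y\in\R^d$ and $Q\in\cK$. So for large $n$, all $Q\in\cK$ and all $|y|\ge\delta|s_n|$,
\[
A(s_n,y;Q)-A(s_n,0;Q)\ge\frac{|y|^2}{4|s_n|}\ge\frac{\delta|y|}4>W_n(0)-W_n(y).
\]
The infimum in the Lax--Oleinik formula can therefore be restricted to $|y|\le\delta|s_n|$. For these $y$, \eqref{eq:U} holds with $P=(s_n,y)$. Thus, for large $n$,
\begin{equation}\label{eq:attract}
\Phi^{s_n,t}W_n(x)-\Phi^{s_n,0}W_n(0)=U_v(t,x),\qquad(t,x)\in\cK.
\end{equation}
This holds on a single event of probability one, for all sequences satisfying \eqref{eq:data}.

Taking $W_n=W\in\HH(v)$ gives (b). If $U$ is a stationary global solution with average velocity $v$, then $W_n=U(-n,\cdot)-U(-n,0)$ satisfies \eqref{eq:data} in probability, with $s_n=-n$. It does so almost surely along a subsequence, and \eqref{eq:attract} gives $U-U(0,0)=U_v$.

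Finally, the law of $U_v(0,\cdot)$ is invariant by (a). Suppose that $W$ has an invariant law on $\HH(v)$ and is independent of $\omega$. Then $\Phi^{-n,0}W-\Phi^{-n,0}W(0)$ has that law for every $n$, and it converges locally uniformly to $U_v(0,\cdot)$ by (b). This proves (c).
\end{proof}

\section{The Shape Theorem}\label{sec:shape}

In this section, the environment is not rescaled, and constants may depend on the law of $\xi$. We start with a bound of the type known for greedy lattice animals~\cite{CGGK}. For $c>0$, let
\[
\Gamma_c(t)=\sup\big\{\xi(\gamma)-cK(\gamma):\ \gamma:[0,t]\to\R^d,\ \gamma(0)=0\big\}.
\]

\begin{lemma}\label{lem:greedy}
If $\E\xi^{q}<\infty$ for some $q>d+1$, then $\E\Gamma_c(t)\le C(c)\,t$ for all $t>0$.
\end{lemma}

\begin{proof}
Let layer $0$ consist of the points with amplitudes at most $1$, and layer $j\ge1$ of those with amplitudes in $(2^{j-1},2^j]$. Layer $j$ has intensity $\lambda_j\le C2^{-jq}$. Put $c_j=c\,2^{-j-1}(j+1)^{-2}$. Let $N_j(t)$ be the supremum, over the same paths, of the number of points of layer $j$ on $\gamma$ minus $c_jK(\gamma)$. Then $\Gamma_c\le\sum_j2^jN_j$.

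Bound $e^{N_j(t)}$ by the sum over all time-ordered sequences of points. The Mecke formula gives, for any $\mu>0$,
\[
\E e^{N_j(t)}\le e^{\mu t}\sum_{m\ge0}\Big(e\lambda_j\int_0^\infty(2\pi\tau/c_j)^{d/2}e^{-\mu\tau}\,d\tau\Big)^m.
\]
The series is at most $2$ for $\mu=\mu_j=C(2^{-jq}c_j^{-d/2})^{2/(d+2)}$. The function $\E N_j(t)$ is superadditive, since a nearly optimal path can be continued in the independent environment after time $t$. Hence $\E N_j(t)\le\mu_jt$. Finally, $\sum_j2^j\mu_j<\infty$ because $q>d+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
Write $Y_t=-A(0,0;t,0)\ge0$. Its mean is superadditive and at most $\E\Gamma_1(t)$. So $f=\lim_{t\to\infty}\E Y_t/t$ is finite and nonnegative.

A minimizer $\gamma$ for $Y_t$ has $\xi(\gamma)\ge K(\gamma)$. Thus $K(\gamma)\le2\Gamma_{1/2}(t)$, and $\E K(\gamma)\le Ct$. Deleting a forcing point decreases $Y_t$ by at most its amplitude, and only if the point lies on $\gamma$. The Poincar\'e inequality for Poisson processes and the Mecke formula, see~\cite{LP}, bound the variance by the expected sum of the squares of these decrements. Applying Lemma~\ref{lem:greedy} to the amplitudes $\xi^2$, we obtain
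\[
\operatorname{Var}Y_t\le\E\sum_{\text{points on }\gamma}\xi^2\le Ct+\E K(\gamma)\le Ct.
\]

Let $\eta=1/(2d+2)$, $t\ge1$ and $\tau=t^{1-\eta}$. Let $z$ be the position at time $t$ of a minimizer $\gamma$ for $Y_{2t}$. Since $|z|^2\le2tK(\gamma)$, we have $\Prb\{|z|>t^{1+\eta}\}\le Ct^{-2\eta}$. As $\|Y_{2t}\|_2\le Ct$, this event contributes at most $C\tau$ to $\E Y_{2t}$.

Outside this event, $z$ is within distance $\tau$ of a point $z'$ of a fixed net of size $Ct^{2\eta d}$. Adding straight segments, we get
\[
Y_{2t}\le-A(0,0;t+\tau,z')-A(t-\tau,z';2t,0)+\tau.
\]
By shear invariance, for each net point, each of the first two terms is bounded above by a copy of $Y_{t+\tau}$. The expected maximum of these copies over the net is at most $\E Y_{t+\tau}+Ct^{\eta d+1/2}=\E Y_{t+\tau}+C\tau$. Therefore $\Delta(t)=ft-\E Y_t\ge0$ satisfies
\[
\Delta(2t)\ge2\Delta(t+\tau)-C\tau.
\]
So for every large $s=t+\tau$, the number $s'=2t\in[3s/2,2s]$ satisfies $\Delta(s)/s\le\Delta(s')/s'+Cs^{-\eta}$. Iterating and using $\Delta(s)/s\to0$, we obtain $\Delta(s)\le Cs^{1-\eta}$. Since $h(s)\le\Delta(s)+C\sqrt s$, it follows that $\chi\le1-\eta$.

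Now take a large $s$ for which \eqref{eq:tail} holds, and let $T=3/\Prb\{\xi>s\}\le3s^\alpha$. The number $Z$ of forcing points in $[T/3,2T/3)\times[0,1]^d$ with amplitudes above $s$ is Poisson with mean $1$. Add one independent point of this kind to $\omega$. The law of the resulting environment has density $Z$ with respect to $\Prb$, and $\E Z^2=2$.

Suppose that $h\le s/8$ on $(0,T]$. Consider the surpluses in $\omega$ from $(0,0)$ to the added point and from there to $(T,0)$. With probability at least $1/2$, their sum is at least $-s/2$. In that case $w_T\ge s/2-d\ge s/3$ in the enlarged environment. The Cauchy--Schwarz inequality gives $\Prb\{w_T\ge s/3\}\ge1/8$, so $h(T)\ge\E(w_T)_+\ge s/24$.

In either case, $h(t)\ge s/24$ for some $t\le3s^\alpha$. By \eqref{eq:trivial}, these $t$ tend to infinity with $s$. Hence $\chi\ge1/\alpha$.
\end{proof}

\section{Proofs of Auxiliary Lemmas}\label{sec:aux}

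\begin{proof}[Proof of Lemma~\ref{lem:exist}]
By Lemma~\ref{lem:greedy}, the variables $\Gamma_{1/2}(n)$, $n\in\N$, and all their integer time shifts are almost surely finite. Extend a path $\gamma$ from $P$ to $Q$ backwards by a segment starting at $(m,0)$, where $m$ is an earlier integer time. This shows that $A(\gamma)\ge\frac12K(\gamma)-C(\omega)$, with $C(\omega)$ depending only on $P$ and the time of $Q$.

So paths of bounded action stay in a bounded set, which contains finitely many forcing points. Replacing a path by the polygon through its forcing points decreases its action, and strictly so unless the two coincide. Thus minimizers exist and are finite in number, and $A(P;t,\cdot)$ is locally a minimum of finitely many continuous functions.

Consider two polygons with the same endpoints and different sets of interior vertices. Choose a vertex belonging to only one of them. As a function of its position, the difference of the two actions is a nonconstant quadratic polynomial, so it vanishes on a null set. Both uniqueness statements now follow from the Mecke formula.
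\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:moments}]
Let $H(t)=\|(w_t)_-\|_p$. By \eqref{eq:chain}, $(w_t)_-$ is at most a sum of $m$ independent copies of $(w_{t/m})_-$. Rosenthal's inequality for nonnegative variables gives
\[
H(t)\le C_p\big(mh(t/m)+m^{1/p}H(t/m)\big).
\]
For any $t'$, the quantity $H^*=\sup_{t\le t'}H(t)/g(t)$ is finite by \eqref{eq:trivial}. Since $g(t/m)\le m^{-b}g(t)$, we have $H^*\le2C_pm+C_pm^{1/p-b}H^*$. As $p>1/b$, we can fix $m$ with $C_pm^{1/p-b}\le1/2$. Then $H^*\le4C_pm$, whatever $t'$ is.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:uniform}]
Let $I(t,r)$ be the set of pairs $(s,y),(s',x)$ with $s,s'\in[0,t]$, $s'-s\ge t/8$ and $|x|,|y|\le r$. We first prove that
\begin{equation}\label{eq:tube}
\Prb\Big\{\sup_{I(t,r)}|w|>C_3\frac{r^2}t\Big\}\le C\,\frac{tg(t)}{r^2}.
\end{equation}
Put $\tau_j=2^{-j}t$ and $r_j=\sqrt{\tau_jg(\tau_j)}$. Then $2^{-j}r_0\le r_j\le r_0$ and $g(\tau_j)\le2^{-bj}g(t)$. We may assume that $r\ge r_0$, since otherwise \eqref{eq:tube} is trivial.

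For $j\ge6$, let $P_j$ be the point with time $\tau_j(\lfloor s/\tau_j\rfloor+2)$ whose position is a nearest point of $r_j\Z^d$ to $y$. Then $P_j$ is later than $P_{j+1}$ by $\tau_j/2$ or $\tau_j$, and $k(P_{j+1},P_j)\le Cg(\tau_j)$. Define points $Q_j$ before $(s',x)$ in the same way, with time reversed. The link from $P_6$ to $Q_6$ lasts at least $t/16$, so $k(P_6,Q_6)\le Cr^2/t$. Apply \eqref{eq:chain} to
\[
(s,y),\,P_J,\dots,P_6,\,Q_6,\dots,Q_J,\,(s',x),
\]
and let $J\to\infty$. By \eqref{eq:trivial}, the loss on the two outer links tends to zero. We obtain
\[
w(s,y;s',x)\ge-Cr^2/t-2\sum_{j\ge5}\Xi_j.
\]
Here $\Xi_5$ is the maximum of $w_-$ over all possible middle links. For $j\ge6$, $\Xi_j$ is the maximum of $w_-$ over all possible links $(P_{j+1},P_j)$ and $(Q_j,Q_{j+1})$.

The maximum defining $\Xi_j$ has at most $C2^{(d+1)j}(r/r_0)^{2d}$ terms. By Lemma~\ref{lem:moments} and the choice of $p$,
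\[
\Big\|\sum_j\Xi_j\Big\|_p\le C\sum_j2^{(d+1)j/p}(r/r_0)^{2d/p}\,2^{-bj}g(t)\le Cg(t)(r/r_0)^{1/2}.
\]
Since $r^2/t=g(t)(r/r_0)^2$, Markov's inequality gives $\Prb\{\sum_j\Xi_j>r^2/t\}\le C(r_0/r)^2$. This proves the part of \eqref{eq:tube} that concerns $w_-$.

For $w_+$, use \eqref{eq:chain} in the form
\[
w(s,y;s',x)\le w(-t,0;2t,0)-w(-t,0;s,y)-w(s',x;2t,0)+Cr^2/t.
\]
The first term on the right exceeds $r^2/t$ with probability at most $h(3t)t/r^2$. The next two terms are controlled by the bound on $w_-$, applied on $[-t,2t]$ with radius $3r$. This proves \eqref{eq:tube}.

Next, let $R>0$ and $\varepsilon\in(0,1)$, and define $r$ by $C_3r^2=\varepsilon R^2$. The line through a pair in $I(t,R)$ stays within distance $17R$ of the time axis on $[0,t]$. It is therefore within distance $r$ of one of $C\varepsilon^{-d}$ fixed lines. Shearing each of these lines to the axis and using \eqref{eq:tube}, we get
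\[
\Prb\Big\{\sup_{I(t,R)}|w|>\varepsilon\frac{R^2}t\Big\}\le C\varepsilon^{-d-1}\frac{tg(t)}{R^2}.
\]
Apply this on $[-t_j,0]$, for all $i,j\ge0$, with $R=2^iVt_j$ and with $\varepsilon2^{-\kappa j}/4$ in place of $\varepsilon$. If none of the exceptional events occurs, then $E(t,V,\varepsilon)$ holds. Since $g(t_j)\le2^{aj}g(t)$, their probabilities add up to at most
\[
C\varepsilon^{-d-1}\frac{g(t)}{V^2t}\sum_{i,j\ge0}4^{-i}\,2^{(\kappa(d+1)+a-1)j}.
\]
The series converges because $\kappa(d+1)=(1-a)/2$.
\end{proof}

\begin{thebibliography}{CGGK93}

\bibitem[Ale97]{Alex97} K.~S. Alexander, Approximation of subadditive functions and convergence rates in limiting-shape results, {\it Ann. Probab.} 25 (1997).

\bibitem[Ale23]{Alex23} K.~S. Alexander, Geodesics, bigeodesics, and coalescence in first passage percolation in general dimension, {\it Electron. J. Probab.} 28 (2023).

\bibitem[Bak16]{Bak16} Y.~Bakhtin, Inviscid Burgers equation with random kick forcing in noncompact setting, {\it Electron. J. Probab.} 21 (2016).

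\bibitem[BCK14]{BCK} Y.~Bakhtin, E.~Cator, and K.~Khanin, Space-time stationary solutions for the Burgers equation, {\it J. Amer. Math. Soc.} 27 (2014).

\bibitem[BD23]{BD} Y.~Bakhtin and D.~Dow, Differentiability of the shape function for directed polymers in continuous space, arXiv:2303.04224.

\bibitem[BE26]{BE} Y.~Bakhtin and B.~Edidin, Differentiability of shape function for piecewise smooth Lagrangians in Poissonian random environments, arXiv:2610.29966.

\bibitem[BK18]{BK18} Y.~Bakhtin and K.~Khanin, On global solutions of the random Hamilton--Jacobi equations and the KPZ problem, {\it Nonlinearity} 31 (2018).

\bibitem[BL19]{BL} Y.~Bakhtin and L.~Li, Thermodynamic limit for directed polymers and stationary solutions of the Burgers equation, {\it Comm. Pure Appl. Math.} 72 (2019).

\bibitem[BSS23]{BSS} R.~Basu, V.~Sidoravicius, and A.~Sly, Rotationally invariant first passage percolation: concentration and scaling relations, preprint, 2023.

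\bibitem[CGGK93]{CGGK} J.~T. Cox, A.~Gandolfi, P.~S. Griffin, and H.~Kesten, Greedy lattice animals I: upper bounds, {\it Ann. Appl. Probab.} 3 (1993).

\bibitem[DGR21]{DGR} A.~Dunlap, C.~Graham, and L.~Ryzhik, Stationary solutions to the stochastic Burgers equation on the line, {\it Comm. Math. Phys.} 382 (2021).

\bibitem[EKMS00]{EKMS} W.~E, K.~Khanin, A.~Mazel, and Ya.~Sinai, Invariant measures for Burgers equation with stochastic forcing, {\it Ann. of Math.} 151 (2000).

\bibitem[GHZ23]{GHZ} S.~Ganguly, M.~Hegde, and L.~Zhang, Brownian bridge limit of path measures in the upper tail of KPZ models, preprint, 2023.

\bibitem[HK03]{HK} V.~H. Hoang and K.~Khanin, Random Burgers equation and Lagrangian systems in non-compact domains, {\it Nonlinearity} 16 (2003).

\bibitem[HN01]{HN} C.~D. Howard and C.~M. Newman, Geodesics and spanning trees for Euclidean first-passage percolation, {\it Ann. Probab.} 29 (2001).

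\bibitem[IK03]{IK} R.~Iturriaga and K.~Khanin, Burgers turbulence and random Lagrangian systems, {\it Comm. Math. Phys.} 232 (2003).

\bibitem[JRS26]{JRS} C.~Janjigian, F.~Rassoul-Agha, and T.~Sepp\"al\"ainen, Differentiability of the shape function in the planar corner growth model, arXiv:2611.33433.

\bibitem[Kif97]{Kifer} Y.~Kifer, The Burgers equation with a random force and a general model for directed polymers in random environments, {\it Probab. Theory Related Fields} 108 (1997).

\bibitem[Li26]{Li} L.~Li, Global solutions for continuous-time Burgers equations and infinite-volume polymer measures, arXiv:2611.08355.

\bibitem[LN96]{LN} C.~Licea and C.~M. Newman, Geodesics in two-dimensional first-passage percolation, {\it Ann. Probab.} 24 (1996).

\bibitem[LP17]{LP} G.~Last and M.~Penrose, {\it Lectures on the Poisson Process}, Cambridge University Press, 2017.

\bibitem[New95]{Newman} C.~M. Newman, A surface view of first-passage percolation, {\it Proceedings of the International Congress of Mathematicians (Z\"urich, 1994)}, Birkh\"auser, 1995.

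\bibitem[Ope26]{OAI1} OpenAI, Strict convexity and differentiability of the planar exponential first-passage limit shape, preprint, 2026, github.com/openai/math.

\bibitem[vdB96]{vdB} J.~van den Berg, A note on disjoint-occurrence inequalities for marked Poisson point processes, {\it J. Appl. Probab.} 33 (1996).

\end{thebibliography}

\end{document}
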